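\documentclass{amsart}

\usepackage[english]{babel}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\ep}{\varepsilon}
\newcommand{\n}{\mathbf{n}}
\newcommand{\ud}{\,\mathrm{d}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\title[The BKT phase of principal chiral models]{The Berezinskii--Kosterlitz--Thouless phase\\ of principal chiral models:\\ $U(N)$ spins and polar condensates}
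\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that the two dimensional $U(N)$ principal chiral lattice model has a Berezinskii--Kosterlitz--Thouless phase for every $N$. At low temperature, the two-point function of the determinant is bounded above and below by powers of the distance, with exponents proportional to the temperature. This establishes the massless phase predicted by Green and Samuel in 1981. The same bounds hold for every compact connected Lie group that is not semisimple, and for the pair field in a lattice model of polar spinor condensates.

In these systems the elementary vortices can be fractional, and are then tied to defects of the non-abelian part of the spin. We absorb that part into a random environment for an integer flow, and prove an estimate of Fr\"ohlich--Spencer type that does not depend on the environment.
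\end{abstract}
\vspace{.5cm}

\noindent{\bf Mathematical Classification:} 82B20, 82B26, 60K35, 81T25

\tableofcontents

\section*{Introduction}

The low temperature behavior of a planar spin system with continuous symmetry depends strongly on the space in which the spins live. For the circle, Berezinskii \cite{Be} and Kosterlitz and Thouless \cite{KT} discovered a phase, now called BKT, in which vortices are bound in pairs and correlations decay like a power. Its existence was proved by Fr\"ohlich and Spencer \cite{FS}. For spheres of dimension at least two, Polyakov \cite{Po} predicted exponential decay at every positive temperature, and this has recently been proved \cite{OAI,DHY,Li}. The case of the three dimensional sphere is the $SU(2)$ principal chiral model.

This paper deals with systems in which a circle is coupled to a non-abelian degree of freedom. The basic example is the $U(N)$ principal chiral model, with energy
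\begin{equation}\label{intro-UN}
H(U)=-\sum_{\langle x,y\rangle}\re\tr(U_xU_y^{-1}),\qquad U_x\in U(N),
\end{equation}
the sum running over the edges of the square lattice. Since $U(N)=(U(1)\times SU(N))/\Z_N$, its elementary vortices are fractional. Along a loop on which $\det U$ winds once, the central phase turns only by $2\pi/N$, and the loop is closed by a twist of the $SU(N)$ component. Green and Samuel \cite{GrS} argued that the determinant undergoes a transition like that of the $XY$ model, and stays massless at all lower temperatures. The prediction is discussed in \cite{CRV} and \cite[Section 7.2]{RCV}, and is supported by simulations and by weak coupling computations \cite{CRV,BCCP}. To our knowledge, it has not been proved for any $N\ge2$.

The same structure appears in cold gases. The order parameter of a polar spin-one condensate is $e^{i\theta}\n$, with $\n$ a unit vector in $\R^3$, and the corresponding lattice energy is
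\begin{equation}\label{intro-polar}
H(\n,\theta)=-\sum_{\langle x,y\rangle}(\n_x\cdot\n_y)\cos(\theta_x-\theta_y).
\end{equation}
A half turn of $\theta$ can be compensated by reversing $\n$, so that there are half vortices. Mukerjee, Xu and Moore \cite{MXM} predicted that planar polar condensates form a paired superfluid, with algebraic order in $e^{2i\theta}$.

The existing proofs of a BKT phase concern circle-valued spins. The original argument \cite{FS} is a multiscale expansion for the dual integer-valued height function; Garban and Sep\'ulveda \cite{GS} extended it to Gaussian heights with arbitrary shifts. A second approach \cite{EL,AHPS} starts from the delocalization theorem of Lammers \cite{La} and uses correlation inequalities. Disordered couplings are treated in \cite{DG,DEG}, and interactions that allow fractional vortices in \cite{Pl}. If one conditions on the non-abelian component in \eqref{intro-UN}, the central phase becomes a frustrated $XY$ model. Its disorder is correlated in a way that is not known, and Ginibre's inequality \cite{Gi} gives no lower bound for it.

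Let us state what we prove. If $\beta$ is large enough, then for the model \eqref{intro-UN} on a torus
\begin{equation}\label{intro-result}
\tfrac14\,|x-y|^{-C/\beta}\le\big\langle\det U_x\,\overline{\det U_y}\big\rangle_\beta\le 2\,|x-y|^{-c/\beta},
\end{equation}
with positive constants depending only on $N$, up to distances comparable with the side of the torus. In Theorem \ref{mainthm} we prove this for every compact connected Lie group with a nontrivial character, and in Theorem \ref{polarthm} for the pair field of \eqref{intro-polar}. The upper bound is an application of the method of McBryan and Spencer \cite{MS}; the new statement is the lower bound.

The proof has two parts. First, we extract from the Boltzmann factor of almost every edge a high power of a Villain weight in the determinant. This can be done in such a way that what remains has nonnegative character coefficients. On a bipartite graph, integrating out the spins then produces nonnegative amplitudes. The two-point function is thus bounded below by the average cost of adding a source and a sink to an integer flow, in the presence of random background charges about which nothing is known.

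Second, we bound this cost uniformly in the background (Theorem \ref{flowthm}). The plan of this part is due to Fr\"ohlich and Spencer: one decomposes the integrality constraints scale by scale with positive weights, and then translates by a field that is flat on the remaining neutral clusters. In place of their complex translations we average along real ones. This requires only a one-sided bound on the second differences of the logarithms of the edge weights, and it tolerates a small density of arbitrary edges. The translation in two opposite directions is a standard device in Mermin--Wagner arguments \cite{Pf}, and the hierarchical sparseness estimate is of the kind introduced by G\'acs \cite{Ga}.

Our results concern low temperatures and periodic boundary conditions. We do not determine the sharp exponent in \eqref{intro-result} or the nature of the critical point. Nor do we address the exponential decay expected in the non-abelian sector.

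\section{Preliminaries on characters and reflection positivity}

In this section we collect the known facts used in the proofs.

Let $G$ be a compact group, with Haar probability measure $\mathrm dU$. Representations are finite dimensional and unitary. By a \emph{character} we mean a continuous homomorphism $\chi\colon G\to U(1)$. We denote by $\PP(G)$ the cone of functions
\[
f=\sum_\pi c_\pi\tr\pi,\qquad c_\pi\ge0,\qquad\sum_\pi c_\pi\dim\pi<\infty,
\]
where $\pi$ ranges over the irreducible representations. This cone is closed under products. It contains $\exp(t\re\tr\rho)$ for every representation $\rho$ and every $t\ge0$, because $\re\tr\rho=\frac12\tr(\rho\oplus\bar\rho)$.

\begin{theorem}[Compact Lie groups \cite{BtD}]\label{Lie}
Let $G$ be a compact connected Lie group.
\begin{itemize}
\item[(a)] If $\rho$ is a faithful representation, every irreducible representation is contained in a tensor power of $\rho\oplus\bar\rho$.
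\item[(b)] $G$ is the product of its commutator subgroup and of the identity component of its center. In particular, $G$ has a nontrivial character if and only if it is not semisimple. Such a character has infinite order, and is nontrivial on a central one-parameter subgroup.
\end{itemize}
\end{theorem}

\begin{theorem}[Chessboard estimate \cite{FILS,Bi}]\label{chess}
Consider a spin system on $(\Z/L\Z)^2$, with $L$ even, given by a product reference measure and the same bounded symmetric interaction on every edge. Let $\mathcal B$ be an event depending on the four spins of a face and invariant under the symmetries of the square, and let $\mathcal B_z$ be its translate to the face $z$. Then, for every set $S$ of faces,
\[
\Prob\Big(\bigcap_{z\in S}\mathcal B_z\Big)\le\Prob\Big(\bigcap_{z}\mathcal B_z\Big)^{|S|/L^2}.
\]
\end{theorem}

We also use two elementary facts. A convolution of positive summable log-concave sequences on $\Z$ is log-concave. A binomial variable with mean at least $\mu$ is smaller than $\mu/2$ with probability at most $e^{-\mu/8}$.

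\section{Description of the models}

\subsection{The lattice}
Let $L\ge4$ be even and let $\T:=(\R/L\Z)^2$. We write $|\zeta-\zeta'|$ for the flat distance on $\T$ and $B(\zeta,r)$ for closed discs. The set of vertices is $\Lambda:=(\Z/L\Z)^2\subset\T$, and $E$ is the set of nearest neighbor edges. Each edge $e$ is oriented from its even endpoint $e^-$ to its odd endpoint $e^+$.

Faces are identified with their centers, which form the set $\Lambda^*:=\Lambda+(\frac12,\frac12)$. We denote by $e^*$ the unit segment going from the face on the right of $e$ to the face on its left. We say that an edge $e$ \emph{lies in} a subset of $\T$ if $e^*$ is contained in it.

\subsection{The energies}
Let $G$ be a compact group and let $\rho$ be a representation. For $U\in G^\Lambda$ set $U_e:=U_{e^-}U_{e^+}^{-1}$. The \emph{principal chiral model} at inverse temperature $\beta$ is the probability measure proportional to
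\begin{equation}\label{chiral}
\exp\Big(\beta\sum_{e\in E}\re\tr\rho(U_e)\Big)\prod_{x\in\Lambda}\mathrm dU_x.
\end{equation}
Given $d\ge2$, the \emph{polar model} has spins $(\n_x,\theta_x)\in\mathbb S^{d-1}\times\R/2\pi\Z$. It is the probability measure whose density with respect to the uniform one is proportional to
\begin{equation}\label{polar}
\exp\Big(\beta\sum_{e\in E}(\n_{e^-}\cdot\n_{e^+})\cos(\theta_{e^-}-\theta_{e^+})\Big).
\end{equation}
In both cases expectations are denoted by $\langle\cdot\rangle_{\beta,L}$.

\subsection{Integer flows}
For $\eta\in\R^E$ we set
\[
\dv\eta(x):=\sum_{e^-=x}\eta_e-\sum_{e^+=x}\eta_e,\qquad\|\eta\|^2:=\sum_e\eta_e^2.
\]
For $u\colon\Lambda^*\to\R$, we let $(\nabla^\perp u)_e$ be the increment of $u$ along $e^*$. Then $\dv\nabla^\perp u=0$.

A \emph{system of weights} is a family $w=(w_e)_{e\in E}$ of summable functions $w_e\colon\Z\to[0,\infty)$. Its partition function with charges $q\in\Z^\Lambda$ is
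\begin{equation}\label{Zq}
Z_w(q):=\sum_{\eta\in\Z^E:\ \dv\eta=q}\ \prod_{e\in E}w_e(\eta_e)<\infty.
\end{equation}
Given $\ep>0$, we call the edge $e$ \emph{$\ep$-regular} if $w_e>0$ and
\begin{equation}\label{regular}
w_e(k+1)\,w_e(k-1)\ge e^{-\ep}\,w_e(k)^2\qquad\text{for all }k\in\Z.
\end{equation}
Otherwise we call it \emph{irregular}. Neither evenness nor log-concavity is required.

\subsection{Extension of the weights to real flows}
If $e$ is $\ep$-regular, the sequence $\log w_e(k)+\ep k^2/2$ is convex. We extend $w_e$ to $\R$ by requiring $\log w_e(s)+\ep s^2/2$ to be affine between consecutive integers, and we set
\[
W(\eta):=\prod_{e\ \ep\text{-regular}}w_e(\eta_e),\qquad\eta\in\R^E.
\]
For all $\eta,b\in\R^E$, the function $s\mapsto\log W(\eta+sb)+\ep\|b\|^2s^2/2$ is convex. Together with the inequality between arithmetic and geometric means, this gives
\begin{align}
W(\eta+b)+W(\eta-b)&\ge2e^{-\ep\|b\|^2/2}\,W(\eta),\label{twosided}\\
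W(\eta+sb)&\le e^{\ep\|b\|^2/8}\big((1-s)W(\eta)+sW(\eta+b)\big),\quad s\in[0,1].\label{between}
\end{align}
In the same way, $w_e(k+s)\le e^{\ep/8}(w_e(k)+w_e(k+1))$ for $k\in\Z$ and $s\in[0,1]$. Hence each extended weight is bounded, and summable along every nonconstant arithmetic progression.

\section{The main results}

\subsection{Power-law decay}

\begin{theorem}\label{mainthm}
Let $G$ be a compact connected Lie group, $\rho$ a faithful representation and $\chi$ a nontrivial character. There exist $\beta_0,c,C>0$, depending only on $(G,\rho,\chi)$, with the following property. For every $\beta\ge\beta_0$, every even $L$ and all $x,y\in\Lambda$ with $1\le|x-y|\le L/20$, the two-point function of the model \eqref{chiral} is real and satisfies the following bounds.

\medskip
\noindent(i) (Lower bound) $\ \big\langle\chi(U_x)\overline{\chi(U_y)}\big\rangle_{\beta,L}\ge\frac14|x-y|^{-C/\beta}$.

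\medskip
\noindent(ii) (Upper bound) $\ \big\langle\chi(U_x)\overline{\chi(U_y)}\big\rangle_{\beta,L}\le2|x-y|^{-c/\beta}$.
\end{theorem}

Taking $G=U(N)$, the defining representation and $\chi=\det$, we obtain \eqref{intro-result}.

\begin{theorem}\label{polarthm}
Let $d\ge2$. There exist $\beta_0,c,C>0$, depending only on $d$, such that for $\beta,L,x,y$ as in Theorem \ref{mainthm} the polar model \eqref{polar} satisfies
\[
\tfrac14|x-y|^{-C/\beta}\le\big\langle\cos2(\theta_x-\theta_y)\big\rangle_{\beta,L}\le2|x-y|^{-c/\beta}.
\]
\end{theorem}

\begin{remark}
The bounds pass to every limit point of the torus measures as $L\to\infty$, and then hold for all $x\ne y$ in $\Z^2$. In particular, the corresponding susceptibility is infinite for large $\beta$. For small $\beta$ the same correlations decay exponentially, by Dobrushin's criterion \cite[Chapter 8]{Ge}. Therefore all these models have a phase transition.
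\end{remark}

\subsection{The cost of a source and a sink}
Both lower bounds are deduced from the following estimate.

\begin{theorem}\label{flowthm}
There exist absolute constants $\ep_0,C_0>0$ with the following property. Let $0<\ep\le\ep_0$. Let $(w,q)$ be a random pair, taking countably many values, formed by a system of weights and by charges with $Z_w(q)>0$. Assume that
\begin{equation}\label{rare}
\Prob(\text{no edge of $S$ is $\ep$-regular})\le\ep_0^{|S|}\qquad\text{for all }S\subset E.
\end{equation}
Then, for all $x,y\in\Lambda$ with $1\le|x-y|\le L/20$, setting $p:=\mathbf 1_x-\mathbf 1_y$,
\begin{equation}\label{flowbound}
\E\,\frac{Z_w(q+p)+Z_w(q-p)}{Z_w(q)}\ge(2|x-y|)^{-C_0\ep}.
\end{equation}
\end{theorem}

Apart from $Z_w(q)>0$, nothing is assumed on the law of $q$ or on its dependence on $w$.

\section{Proof of Theorem \ref{flowthm}}

For real flows, \eqref{flowbound} would follow from \eqref{twosided}, by taking for $b$ a flow from $x$ to $y$ with $\|b\|^2$ of order $\log|x-y|$. We shall replace the counting measure in \eqref{Zq} by a sum of measures with the same total partition functions, most of which are invariant under such a translation. In this section $C$ denotes absolute constants.

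\subsection{States and trials}
We condition on $(w,q)$. For $\A\subset\Lambda^*$ and $\F\subset E$, let $\mathcal H(\A,\F)$ be the group of all $b\in\R^E$ such that
\[
b=0\text{ on }\F,\qquad b-\nabla^\perp a\in\Z^E\ \text{ for some }a\colon\Lambda^*\to\R\text{ with }a(\A)\subset\Z.
\]
A \emph{state} is a triple $(\nu,\A,\F)$, where $\F$ contains all irregular edges and $\nu$ is a Radon measure on $\R^E$ that is invariant under translations by $\mathcal H(\A,\F)$ and has finite \emph{masses}
\[
Z_\nu(q'):=\int_{\{\dv\eta=q'\}}W\ud\nu,\qquad q'\in\Z^\Lambda.
\]
The faces in $\A$ are called \emph{active} and the edges in $\F$ \emph{frozen}.

In the \emph{initial state} all faces are active, exactly the irregular edges are frozen, and
\[
\nu_0:=\sum_{\eta\in\Z^E}\Big(\prod_{e\text{ irregular}}w_e(\eta_e)\Big)\delta_\eta.
\]
Here $\mathcal H(\A,\F)$ consists of the integer flows vanishing on $\F$, so this is a state. Moreover $Z_{\nu_0}=Z_w$.

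\begin{lemma}\label{trial}
Let $(\nu,\A,\F)$ be a state. Let $u\colon\Lambda^*\to[0,1]$ satisfy $u(\A)\subset\{0,1\}$, and assume that $b:=\nabla^\perp u$ is nonzero and vanishes on $\F$. Set $\CC:=\A\cap\{u=1\}$, and let $\F'\subset E$ be such that any two faces of $\CC$ are joined by a path of segments $e^*$ with $e\in\F'$. Then there exist states
\[
(\nu^{\rm s},\A\setminus\CC,\F\cup\F')\qquad\text{and}\qquad(\nu^{\rm f},\A,\F\cup\supp b)
\]
such that, for every $q'\in\Z^\Lambda$,
\begin{equation}\label{masses}
Z_\nu(q')=Z_{\nu^{\rm s}}(q')+Z_{\nu^{\rm f}}(q'),\qquad Z_{\nu^{\rm f}}(q')\le\tfrac14\ep\|b\|^2Z_\nu(q').
\end{equation}
\end{lemma}

\begin{proof}
Set $\mathcal H:=\mathcal H(\A,\F)$ and $\kappa:=\ep\|b\|^2/8$. Notice that $b\in\mathcal H$ and $\dv b=0$. Define
\[
\overline W(\eta):=\int_0^1W(\eta+sb)\ud s,\qquad\Sigma(\eta):=\sum_{n\in\Z}W(\eta+nb),
\]
\[
Q(\eta):=\frac1{\Sigma(\eta)}\int_0^1\Sigma(\eta+sb)\ud s.
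\]
The function $\Sigma$ is positive and $b$-periodic. It is finite because $b$ is nonzero on some regular edge. Summing \eqref{between} along $\eta+\Z b$, we get $\Sigma(\eta+sb)\le e^\kappa\Sigma(\eta)$ for $s\in[0,1]$. The same inequality at the point $\eta+sb$, with $1-s$ in place of $s$, gives $\Sigma(\eta)\le e^\kappa\Sigma(\eta+sb)$. Therefore
\begin{equation}\label{Qbound}
e^{-\kappa}\le Q\le e^\kappa.
\end{equation}
Moreover, $Q(\eta)$ depends only on the restriction of $\eta$ to $\supp b$, since all other factors of $W$ cancel.

Let $\bar\nu$ be the average of the translates of $\nu$ by $sb$, $s\in[0,1]$, and set
\[
\nu^{\rm s}:=e^{-\kappa}\bar\nu,\qquad\nu^{\rm f}:=(1-e^{-\kappa}Q)\,\nu.
\]
By \eqref{Qbound}, the density of $\nu^{\rm f}$ lies in $[0,2\kappa]$. This proves the inequality in \eqref{masses}. The set $\Omega:=\{\dv\eta=q'\}$ is invariant under translations by $\R b$. Using the invariance of $\nu$ and $\Sigma$ under $\Z b$, we find
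\begin{multline*}
\int_\Omega WQ\ud\nu=\sum_{n\in\Z}\int_\Omega\frac{W(\eta)\,\overline W(\eta+nb)}{\Sigma(\eta)}\ud\nu(\eta)\\
=\sum_{n\in\Z}\int_\Omega\frac{W(\eta-nb)\,\overline W(\eta)}{\Sigma(\eta)}\ud\nu(\eta)=\int_\Omega\overline W\ud\nu=\int_\Omega W\ud\bar\nu.
\end{multline*}
This proves the identity in \eqref{masses}.

It remains to check the invariance properties. Translations by elements of $\mathcal H(\A,\F\cup\supp b)$ preserve both $\nu$ and $Q$, hence $\nu^{\rm f}$. The measure $\bar\nu$ is invariant under $\mathcal H+\R b$. Let $b'\in\mathcal H(\A\setminus\CC,\F\cup\F')$, and let $a$ be a function associated with $b'$ as in the definition of this group. Since $b'=0$ on $\F'$, the increments of $a$ along the corresponding segments are integers. Hence there is $s\in\R$ such that $a-s$ is integer-valued on $\CC$. Then $a-su$ is integer-valued on $\A$, and $b'-sb$ vanishes on $\F$. Thus $b'-sb\in\mathcal H$, so that $\nu^{\rm s}$ is invariant under $b'$.
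\end{proof}

Suppose that $Z_\nu(q)>0$. A \emph{trial} with data $(u,\F')$ replaces the current state by the first state of Lemma \ref{trial} (\emph{success}) or by the second (\emph{failure}). The two outcomes are given probabilities $Z_{\nu^{\rm s}}(q)/Z_\nu(q)$ and $Z_{\nu^{\rm f}}(q)/Z_\nu(q)$. Conditionally on everything that precedes it,
\begin{equation}\label{failprob}
\text{a trial fails with probability at most }\tfrac14\ep\|\nabla^\perp u\|^2.
\end{equation}

We shall start from the initial state and perform a bounded number of trials, each chosen according to the previous outcomes. Let $\nu_*$ be the final measure. A given sequence of outcomes has probability $Z_{\nu_*}(q)/Z_w(q)$. Since the masses add up for every value of the charges, we obtain
\begin{equation}\label{leaves}
\frac{Z_w(q')}{Z_w(q)}\ge\E\Big[\frac{Z_{\nu_*}(q')}{Z_{\nu_*}(q)}\,\Big|\,w,q\Big]\qquad\text{for all }q'\in\Z^\Lambda.
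\end{equation}
From now on $\Prob$ and $\E$ refer both to $(w,q)$ and to the outcomes of the trials.

\subsection{The multiscale procedure}
Set $\ell_k:=\ell_0^{(3/2)^k}$ and $R_k:=\ell_k^{5/4}$. We fix the absolute constant $\ell_0\ge3^{16}$ so large that, for all $k\ge0$,
\begin{equation}\label{scales}
\begin{gathered}
24R_k\le\ell_{k+1},\qquad\sum_{j<k}2R_j\le\frac{\ell_k}2,\\
\prod_{j\ge0}\Big(1-\frac{12R_j}{\ell_{j+1}}\Big)^{-1}\le2,\qquad\sum_{j\ge0}400\,\ell_j^{-5}\le\frac12.
\end{gathered}
\end{equation}
We define $\ep_0:=\ell_0^{-8}/3$. Let $D:=|x-y|$, and let $K\ge0$ be the least integer such that $D<\ell_{K+1}$.

\begin{lemma}\label{procedure}
There is a procedure, consisting of a bounded number of trials, that produces sets $\Lambda^*\supset X_0\supset\dots\supset X_K$ and maps $\Phi_0,\dots,\Phi_{K-1}\colon\T\to\T$ with the following properties. Set $\Psi_0:=\mathrm{id}$ and $\Psi_{k+1}:=\Phi_k\circ\Psi_k$. For $0\le k\le K$, in the state reached when $X_k$ is defined:
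\begin{itemize}
\item[(a)] every active face is within distance $1$ of $X_k$;
\item[(b)] every frozen edge $e$ lies in $B(z,1)$ for some $z\in X_k$, or else $\Psi_k$ is constant on $e^*$.
\end{itemize}
Moreover, for $0\le k\le K$:
\begin{itemize}
\item[(c)] $\Psi_k$ is $2$-Lipschitz and moves points by at most $\ell_k/2$; if $k<K$, then $\Phi_k$ fixes all points at distance more than $\ell_{k+1}/6$ from $X_k$;
\item[(d)] $\Prob(S\subset X_k)\le\ell_k^{-8|S|}$ for every set $S\subset\Lambda^*$ whose points have mutual distances larger than $\ell_k$.
\end{itemize}
\end{lemma}

\begin{proof}
The proof is divided into four steps.

{\it Step 1: The lattice scale.} We visit the faces in a fixed order. If none of the four sides of the current face $z$ is frozen, we perform a trial with $u=\mathbf 1_z$ and $\F'=\emptyset$. In case of success $z$ ceases to be active, and in case of failure its four sides become frozen. By \eqref{failprob}, failure has conditional probability at most $\ep$.

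Assign to each face its upper and its right side, so that every edge is assigned to exactly one face. Let $X_0$ consist of the faces where a trial failed and of those to which an irregular edge is assigned. Every frozen edge is a side of a face in $X_0$, and every face that is still active has a frozen side. This proves (a) and (b) for $k=0$.

By \eqref{rare}, the probability that an irregular edge is assigned to each face of a set $S'$ is at most $(2\ep_0)^{|S'|}$. Summing over $S'\subset S$, we get
\[
\Prob(S\subset X_0)\le(2\ep_0+\ep)^{|S|}\le\ell_0^{-8|S|},
\]
which is (d) for $k=0$.

{\it Step 2: The trials at scale $k$.} Let $k<K$ and assume that $X_k$ and $\Psi_k$ have been constructed. Since $\ell_{k+1}\le D\le L/20$, all discs below are Euclidean.

We call $z\in X_k$ \emph{isolated} if there is no $z'\in X_k$ with $\ell_k<|z-z'|\le\ell_{k+1}/3$. By a fixed rule, choose a maximal set $Y_k$ of isolated points with mutual distances larger than $\ell_k$. Its elements are called \emph{centers}. Their mutual distances exceed $\ell_{k+1}/3$, and every isolated point is within distance $\ell_k$ of a center.

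Set $I:=\lfloor\frac14\log_3\ell_k\rfloor-1$ and $r_i:=3^i\ell_k$. Then $I\ge\frac18\log_3\ell_k$ and $3r_I\le R_k$. Let $\varphi\colon[0,\infty)\to[0,1]$ be equal to $1$ on $[0,1]$, to $0$ on $[2,\infty)$, and affine on $[1,2]$. We treat the centers one after the other. At the center $z$ we perform trials with
\[
u_i(\zeta):=\varphi\big(|\Psi_k(\zeta)-z|/r_i\big),\qquad\F':=\{\text{edges lying in }B(z,R_k)\},
\]
for $i=1,\dots,I$, and we stop at the first success.

Let us check the assumptions of Lemma \ref{trial}. Let $z'\in X_k$. If $|z'-z|\le\ell_k$, then $u_i=1$ on $B(z',1)$, by (c). Otherwise $|z'-z|>\ell_{k+1}/3$, and $u_i=0$ on $B(z',1)$, by (c) and \eqref{scales}. In view of (a) and (b), $u_i$ takes only the values $0$ and $1$ on active faces, and $b_i:=\nabla^\perp u_i$ vanishes on the edges frozen before scale $k$. Furthermore, $\CC$ is the set of active faces in $B(z,\ell_k+1)$, and these are connected through $\F'$.

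If $(b_i)_e\ne0$, then one endpoint $\zeta$ of $e^*$ satisfies $|\Psi_k(\zeta)-z|<2r_i$. By (c), the edge $e$ lies in $B(z,3r_i)\subset B(z,R_k)$, and both endpoints satisfy $|\Psi_k(\zeta)-z|<2r_i+2\le r_{i+1}$. Thus $(b_{i'})_e=0$ for all $i'>i$. Since the discs $B(z,R_k)$, $z\in Y_k$, are disjoint, it follows that $b_i$ also vanishes on the edges frozen by earlier trials at scale $k$. Finally $b_i\ne0$, as $u_i$ takes both values $0$ and $1$.

At most $100r_i^2$ edges lie in $B(z,3r_i)$, and $|b_i|\le2/r_i$ on each of them. Hence $\|b_i\|^2\le400$. By \eqref{failprob}, and because $100\ep\le3^{-40}$, the conditional probability that all trials at $z$ fail is at most
\begin{equation}\label{allfail}
(100\ep)^I\le\ell_k^{-5}.
\end{equation}

{\it Step 3: Passage to the next scale.} We obtain $X_{k+1}$ from $X_k$ by removing $X_k\cap B(z,\ell_k)$ for every center $z$ where a trial succeeded.

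The discs $B(z,\ell_{k+1}/6)$, $z\in Y_k$, are disjoint. Outside them we let $\Phi_k$ be the identity. In each of them we let $\Phi_k$ be the radial map that sends $B(z,2R_k)$ to $z$, fixes the boundary circle, and is affine in the radius in between. This map moves points by at most $2R_k$ and has Lipschitz constant at most $(1-12R_k/\ell_{k+1})^{-1}$. Property (c) follows from \eqref{scales}.

An active face within distance $1$ of a removed point belongs to the set $\CC$ of the successful trial, so it is no longer active. This gives (a) for $k+1$. For every center $z$ we have $\Psi_k(B(z,R_k))\subset B(z,2R_k)$, so that $\Psi_{k+1}$ is constant on $B(z,R_k)$. The edges frozen at scale $k$ lie in these discs, and so do the edges lying within distance $1$ of a removed point. This gives (b) for $k+1$.

{\it Step 4: Proof of {\rm(d)}.} Assume (d) for $k$, and let the points of $S$ have mutual distances larger than $\ell_{k+1}$. Suppose that $S\subset X_{k+1}$, and let $S'$ be the set of points of $S$ that are isolated in $X_k$.

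Each $z\in S\setminus S'$ has a partner $z'\in X_k$ with $\ell_k<|z-z'|\le\ell_{k+1}/3$. There are at most $\ell_{k+1}^2=\ell_k^3$ choices for it. The points of $S$ and their partners have mutual distances larger than $\ell_k$, so (d) applies to the set that they form.

Each point of $S'$ is within distance $\ell_k$ of a center, and all trials at this center have failed. These centers are distinct, and they are determined before the trials at scale $k$ begin. Using \eqref{allfail}, we conclude that
\begin{multline*}
\Prob(S\subset X_{k+1})\le\sum_{S'\subset S}\ell_k^{-5|S'|}\,\ell_k^{3|S\setminus S'|}\,\ell_k^{-8(|S|+|S\setminus S'|)}\\
=(2\ell_k^{-13})^{|S|}\le\ell_k^{-12|S|}=\ell_{k+1}^{-8|S|}.\qedhere
\end{multline*}
\end{proof}

\subsection{Insertion of the source and the sink}
Let $(\nu_*,\A_*,\F_*)$ be the final state of the procedure. Consider the event
\[
\mathcal G:=\big\{X_k\cap\big(B(x,6\ell_{k+1})\cup B(y,6\ell_{k+1})\big)=\emptyset\ \text{ for }k=0,\dots,K\big\}.
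\]
For each $k$, the two discs contain at most $400\ell_k^3$ faces. By Lemma \ref{procedure}(d) applied to single faces, and by \eqref{scales}, we have $\Prob(\mathcal G)\ge\frac12$.

\begin{lemma}\label{dipole}
On the event $\mathcal G$ there exists $b\in\mathcal H(\A_*,\F_*)$ such that $\dv b=p$ and $\|b\|^2\le C\log(2D)$.
\end{lemma}

\begin{proof}
Set $\Psi:=\Psi_K$. We first show that
\begin{equation}\label{nearx}
\Psi=\mathrm{id}\text{ on }B(x,\ell_1),\qquad|\Psi(\zeta)-x|\ge\tfrac12|\zeta-x|\quad\text{for all }\zeta\in\T.
\end{equation}
On $\mathcal G$, the map $\Phi_j$ fixes every point of $B(x,5\ell_{j+1})$. This proves the first claim. Let $|\zeta-x|>\ell_1$, and let $k\le K$ be the largest index with $\ell_k<|\zeta-x|$. By Lemma \ref{procedure}(c), $|\Psi_k(\zeta)-\zeta|\le|\zeta-x|/2$. If $k<K$, then $\Psi_k(\zeta)\in B(x,2\ell_{k+1})$, and this point is fixed by every $\Phi_j$ with $j\ge k$. In all cases $\Psi(\zeta)=\Psi_k(\zeta)$, and \eqref{nearx} follows. The same holds with $y$ in place of $x$.

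Let $\alpha\colon\T\setminus\{x,y\}\to\R/\Z$ be a smooth map with degree $1$ around $x$ and $-1$ around $y$, vanishing outside $B(x,3D)$, and such that
\[
|\nabla\alpha(\zeta)|\le C/\dist(\zeta,\{x,y\}).
\]
To construct it, take $\frac1{2\pi}\arg\frac{\zeta-x}{\zeta-y}$ in a complex coordinate. Outside $B(x,2D)$ this function has a bounded real branch, which we multiply by a cut-off.

By \eqref{nearx}, the map $\alpha\circ\Psi$ is locally Lipschitz on $\T\setminus\{x,y\}$, and it satisfies the same gradient bound with a larger constant. It vanishes outside $B(x,4D)$, because either $K=0$ and $\Psi=\mathrm{id}$, or $\Psi$ moves points by at most $\ell_K/2\le D$.

Let $b_e$ be the increment along $e^*$ of a continuous real lifting of $\alpha\circ\Psi$. The gradient bound gives $\|b\|^2\le C\log(2D)$. For $v\in\Lambda$, the number $\dv b(v)$ is the degree of $\alpha\circ\Psi$ on the boundary of the unit square centered at $v$. It is zero for $v\ne x,y$, since the map is continuous on that square. By \eqref{nearx}, it equals $1$ at $x$ and $-1$ at $y$. Hence $\dv b=p$.

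Since $D<\ell_{K+1}$, on $\mathcal G$ the discs $B(z,1)$, $z\in X_K$, do not meet $B(x,4D)$. By Lemma \ref{procedure}(b), $b$ vanishes on $\F_*$. Let $a\colon\Lambda^*\to\R$ be any function that is equal to $\alpha\circ\Psi$ modulo $1$. Then $b-\nabla^\perp a\in\Z^E$, and $a(\A_*)\subset\Z$ by Lemma \ref{procedure}(a). Thus $b\in\mathcal H(\A_*,\F_*)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{flowthm}]
On $\mathcal G$, the measure $\nu_*$ is invariant under the flow $b$ of Lemma \ref{dipole}. By \eqref{twosided},
\begin{multline*}
Z_{\nu_*}(q+p)+Z_{\nu_*}(q-p)=\int_{\{\dv\eta=q\}}\big(W(\eta+b)+W(\eta-b)\big)\ud\nu_*(\eta)\\
\ge2\,(2D)^{-C\ep}Z_{\nu_*}(q).
\end{multline*}
Together with \eqref{leaves} and $\Prob(\mathcal G)\ge\frac12$, this proves \eqref{flowbound}.
\end{proof}

\section{Proof of Theorems \ref{mainthm} and \ref{polarthm}}

\subsection{Reduction to integer flows}
We begin with two lemmas. The first is an elementary positivity property of bipartite graphs, and is the only place where the non-abelian variables are integrated.

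\begin{lemma}\label{positivity}
Let $G$ be a compact group, $\chi$ a character, $f_e\in\PP(G)$ for $e\in E$, and $q\in\Z^\Lambda$. Then
\[
\int\prod_{e\in E}f_e(U_e)\prod_{v\in\Lambda}\chi(U_v)^{q_v}\ud U_v\ge0.
\]
\end{lemma}

\begin{proof}
By linearity we may assume that $f_e=\tr\pi_e$. On the tensor product of the spaces of the $\pi_e$, define
\[
\Pi_-:=\prod_{v\text{ even}}\chi(U_v)^{q_v}\bigotimes_e\pi_e(U_{e^-}),\qquad\Pi_+:=\prod_{v\text{ odd}}\chi(U_v)^{-q_v}\bigotimes_e\pi_e(U_{e^+}).
\]
These are unitary representations of the product of the copies of $G$ at the even vertices, and at the odd vertices, respectively. Their Haar averages are therefore orthogonal projections $P_-$ and $P_+$. The integrand equals $\tr(\Pi_-\Pi_+^*)$, so the integral is $\tr(P_-P_+)=\tr(P_+P_-P_+)\ge0$.
\end{proof}

Let $g(m):=e^{-m^2/2}$ for $m\in\Z$. We denote by $g_j$ the $j$-fold convolution of $g$, with $g_0:=\mathbf 1_{\{0\}}$.

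\begin{lemma}\label{convolution}
For all $j\ge2$ and $k\in\Z$ we have $g_j(k+1)g_j(k-1)\ge e^{-7/j}g_j(k)^2$.
\end{lemma}

\begin{proof}
Let $(m_1,\dots,m_j)$ be distributed on $\{m_1+\dots+m_j=k\}$ with weights proportional to $\prod_ig(m_i)$. Set
\[
f_\pm(m):=\frac{g(m\pm1)}{g(m)},\qquad t_\pm:=\frac{g_j(k\pm1)}{g_j(k)}.
\]
By shifting the summation variables and using the log-concavity of $g_j$, we get
\[
\E[f_\pm(m_1)f_\pm(m_2)]=\frac{g_j(k\pm2)}{g_j(k)}\le t_\pm^2,\qquad\E[f_+(m_1)f_-(m_2)]=1.
\]
Moreover $f_+f_-=e^{-1}$ and $f_\pm(m)^2=e\,g(m\pm2)/g(m)$, whence $\E[f_\pm(m_1)^2]\le e\,t_\pm^2$. The variables $\xi_i:=f_+(m_i)/t_+-f_-(m_i)/t_-$ are exchangeable, so that
\[
0\le\frac1j\,\E\Big[\Big(\sum_i\xi_i\Big)^2\Big]=\E[\xi_1^2]+(j-1)\E[\xi_1\xi_2]\le2(j-1+e)-\frac{2(j-1+e^{-1})}{t_+t_-}.
\]
Since $j-1+e^{-1}\ge j/e$, it follows that
\[
\frac1{t_+t_-}\le1+\frac{e-e^{-1}}{j-1+e^{-1}}\le1+\frac{e^2-1}j\le e^{7/j}.\qedhere
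\]
\end{proof}

We now prove a lower bound for a model with random couplings, which covers both theorems. Let $\rho_1,\dots,\rho_d$ be representations of a compact group $G$. Given nonnegative couplings $\mathbf b=(\beta_{e,i})$, we denote by $\langle\cdot\rangle_{\mathbf b}$ the expectation for the measure on $G^\Lambda$ with density proportional to $\prod_eV_e(U_e)$, where
\[
V_e:=\exp\Big(\sum_{i=1}^d\beta_{e,i}\re\tr\rho_i\Big).
\]

\begin{proposition}\label{general}
Let $\chi$ be a character of infinite order which, for each $i$, is contained in some tensor power of $\rho_i\oplus\bar\rho_i$. There exist $J_0,C_1>0$, depending only on $G$, $\chi$ and the $\rho_i$, with the following property. Let $J\ge J_0$ be an integer, and let $\mathbf b$ be random couplings such that
\begin{equation}\label{weak}
\Prob\big(\max_i\beta_{e,i}<J\text{ for all }e\in S\big)\le(\ep_0/2)^{|S|}\qquad\text{for all }S\subset E.
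\end{equation}
Then, for $1\le|x-y|\le L/20$, the number $\langle\chi(U_x)\overline{\chi(U_y)}\rangle_{\mathbf b}$ is real and
\[
\E\big\langle\chi(U_x)\overline{\chi(U_y)}\big\rangle_{\mathbf b}\ge\tfrac12(2|x-y|)^{-C_1/J}.
\]
\end{proposition}

\begin{proof}
{\it Step 1: Extraction of a Villain weight.} Set
\[
v_i:=\exp(\re\tr\rho_i),\qquad\Theta:=\sum_{m\in\Z}g(m)\chi^m.
\]
By Poisson summation, $\Theta$ is a strictly positive continuous function on $G$.

Suppose that $\chi$ is contained in $(\rho_i\oplus\bar\rho_i)^{\otimes a}$. Then $\chi^m$ is contained in $(\rho_i\oplus\bar\rho_i)^{\otimes a|m|}$ for every $m\in\Z$. Expanding the exponential, we see that the coefficient of $\chi^m$ in $v_i$ is at least $2^{-a|m|}/(a|m|)!$. This decays more slowly than $g(m)$, and the characters $\chi^m$ are distinct. Hence we can fix $\gamma,\gamma_1>0$ such that, for every $i$,
\begin{equation}\label{doeblin}
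h_i:=v_i-\gamma\Theta\in\PP(G),\qquad\gamma_1\le\frac{\gamma\Theta}{v_i}\le1\quad\text{on }G.
\end{equation}

Fix $\mathbf b$. We call the edge $e$ \emph{strong} if $\beta_{e,i}\ge J$ for some $i$, and we select the least such index $i$. Then $V_e=v_i^JV_e'$, where $V_e'$ is positive and belongs to $\PP(G)$. Therefore
\[
V_e=\sum_{j=0}^J\Theta^jf_{e,j},\qquad f_{e,j}:=\binom Jj\gamma^jh_i^{J-j}V_e'.
\]
If $e$ is not strong, we use the same decomposition with $f_{e,0}:=V_e$ and $f_{e,j}:=0$ for $j\ge1$. All the functions $f_{e,j}$ are nonnegative and belong to $\PP(G)$.

Consider the joint law of $U$ and $\mathbf j=(j_e)_{e\in E}$ with weight $\prod_e(\Theta^{j_e}f_{e,j_e})(U_e)$. Given $U$, the $j_e$ are independent. On a strong edge, $j_e$ is binomial with parameters $J$ and $(\gamma\Theta/v_i)(U_e)\ge\gamma_1$. Thus, for every set $S'$ of strong edges,
\[
\Prob(j_e<\gamma_1J/2\text{ for all }e\in S'\mid\mathbf b)\le e^{-\gamma_1J|S'|/8}.
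\]
We combine this with \eqref{weak} and sum over the possible sets $S'\subset S$ of strong edges. If $J_0$ is large enough, we obtain
\begin{equation}\label{fewsteps}
\Prob(j_e<\gamma_1J/2\text{ for all }e\in S)\le\big(\ep_0/2+e^{-\gamma_1J/8}\big)^{|S|}\le\ep_0^{|S|}.
\end{equation}

{\it Step 2: The flow representation.} Given $\mathbf b$ and $\mathbf j$, set $w_e:=g_{j_e}$ and
\[
A_{\mathbf j}(q):=\int\prod_ef_{e,j_e}(U_e)\prod_v\chi(U_v)^{q_v}\ud U_v.
\]
By Lemma \ref{positivity}, $A_{\mathbf j}(q)\ge0$. We have
\[
\Theta^j=\sum_{k\in\Z}g_j(k)\chi^k,\qquad\prod_e\chi(U_e)^{\eta_e}=\prod_v\chi(U_v)^{\dv\eta(v)}.
\]
Hence, for every $p'\in\Z^\Lambda$,
\begin{equation}\label{dual}
\int\prod_e(\Theta^{j_e}f_{e,j_e})(U_e)\prod_v\chi(U_v)^{p'_v}\ud U_v=\sum_{q\in\Z^\Lambda}A_{\mathbf j}(q)\,Z_w(q-p'),
\end{equation}
where all series converge absolutely.

Let $\mathcal Z$ be the partition function of $\langle\cdot\rangle_{\mathbf b}$. By \eqref{dual} with $p'=0$, the numbers $A_{\mathbf j}(q)Z_w(q)/\mathcal Z$ define a conditional law of $(\mathbf j,q)$ given $\mathbf b$. Its $\mathbf j$-marginal is the one of Step 1, and $Z_w(q)>0$ almost surely.

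Next we apply \eqref{dual} with $p'=\pm p$, where $p=\mathbf 1_x-\mathbf 1_y$, and sum over $\mathbf j$. The two resulting correlations are nonnegative and complex conjugate, hence equal. Discarding the terms with $Z_w(q)=0$, we find
\begin{equation}\label{reduction}
2\big\langle\chi(U_x)\overline{\chi(U_y)}\big\rangle_{\mathbf b}\ge\E\Big[\frac{Z_w(q+p)+Z_w(q-p)}{Z_w(q)}\,\Big|\,\mathbf b\Big].
\end{equation}

{\it Step 3: Conclusion.} Set $\ep:=14/(\gamma_1J)$, and take $J_0$ so large that $\ep\le\ep_0$ and $\gamma_1J/2\ge2$. By Lemma \ref{convolution}, every edge with $j_e\ge\gamma_1J/2$ is $\ep$-regular. Thus \eqref{fewsteps} implies \eqref{rare}. The pair $(w,q)$ takes countably many values. The claim follows by averaging \eqref{reduction} over $\mathbf b$ and applying Theorem \ref{flowthm}.
\end{proof}

\subsection{Proof of Theorem \ref{mainthm}(i): the lower bound}
By Theorem \ref{Lie}, Proposition \ref{general} applies with $d=1$, $\rho_1=\rho$, the constant couplings $\beta_{e,1}=\beta$, and $J=\lfloor\beta\rfloor$. For large $\beta$ we have $C_1/J\le2C_1/\beta\le1$, and (i) follows with $C=2C_1$.\qed

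\subsection{Proof of Theorem \ref{mainthm}(ii): the upper bound}
We follow \cite{MS}. By Theorem \ref{Lie}(b), there is a central one-parameter subgroup $(\omega_t)_{t\in\R}$ with $\chi(\omega_t)=e^{it}$. Write $\rho(\omega_t)=e^{itT}$, with $T$ Hermitian.

The substitution $U_v\mapsto\omega_{t_v}U_v$ does not change the integral that defines the correlation, and the new integrand is an entire function of $(t_v)_{v\in\Lambda}$. We may therefore take $t_v=ia_v$, with $a$ real. Setting $\alpha_e:=a_{e^-}-a_{e^+}$, the real part of the interaction on $e$ becomes
\[
\re\tr\big(\cosh(\alpha_eT)\rho(U_e)\big)\le\re\tr\rho(U_e)+\tr\big(\cosh(\alpha_eT)-\mathrm{Id}\big).
\]
Hence, if $|\alpha_e|\le1$ for all $e$,
\begin{equation}\label{MSbound}
\big|\big\langle\chi(U_x)\overline{\chi(U_y)}\big\rangle_{\beta,L}\big|\le\exp\Big(-(a_x-a_y)+C_T\beta\sum_e\alpha_e^2\Big),
\end{equation}
where $C_T$ depends only on $T$. Let $\beta\ge1$, $0<\tau\le1$ and $D=|x-y|$, and choose
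\[
a_v:=\frac\tau\beta\Big(\log\frac D{\max\{|v-x|,1\}}\Big)_+.
\]
Then $|\alpha_e|\le1$, $a_x-a_y=(\tau/\beta)\log D$, and $\sum_e\alpha_e^2\le C(\tau/\beta)^2\log(2D)$ with an absolute constant $C$. If $CC_T\tau\le\frac12$, the right hand side of \eqref{MSbound} is at most $2D^{-\tau/(2\beta)}$.\qed

\subsection{Proof of Theorem \ref{polarthm}}
The upper bound follows as above from the translation $\theta_v\mapsto\theta_v+ia_v$. Indeed, the real part of the interaction on $e$ increases by at most $\cosh\alpha_e-1$.

For the lower bound we condition on the moduli of the components of $\n$, as is done for the Heisenberg model in \cite{CC}. Write $\n_{v,i}=\sigma_{v,i}|\n_{v,i}|$. Given the moduli, the variables $U_v:=(\sigma_v,e^{i\theta_v})$ take values in $G:=\{\pm1\}^d\times U(1)$. Their law is $\langle\cdot\rangle_{\mathbf b}$, with
\[
\rho_i(\sigma,z):=\sigma_iz,\qquad\beta_{e,i}:=\beta\,|\n_{e^-,i}|\,|\n_{e^+,i}|.
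\]
The character $\chi(\sigma,z):=z^2$ has infinite order and equals $\rho_i\otimes\rho_i$ for every $i$.

Set $J:=\lfloor\beta/(2d)\rfloor$. We call $e$ \emph{misaligned} if $|\n_{e^-}\cdot\n_{e^+}|<\frac12$. Since
\[
\max_i\beta_{e,i}\ge\frac\beta d\,|\n_{e^-}\cdot\n_{e^+}|,
\]
every edge with $\max_i\beta_{e,i}<J$ is misaligned. It remains to verify \eqref{weak}.

Let $\mathcal B_z$ be the event that some side of the face $z$ is misaligned. If $\mathcal B_z$ holds for all $z$, then at least $L^2/2$ of the $2L^2$ edges are misaligned, and the weight \eqref{polar} is at most $\exp(\beta(2-\frac14)L^2)$. On the other hand, restrict all spins to a fixed neighborhood of one point, so small that the interaction on each edge is at least $\frac{15}{16}$. This shows that the partition function is at least $\kappa_d^{L^2}\exp(\beta(2-\frac18)L^2)$, with $\kappa_d>0$ depending only on $d$. By Theorem \ref{chess}, for every set $S^*$ of faces,
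\[
\Prob\Big(\bigcap_{z\in S^*}\mathcal B_z\Big)\le\big(\kappa_d^{-1}e^{-\beta/8}\big)^{|S^*|}.
\]
Any set $S$ of edges borders at least $|S|/4$ faces. Hence \eqref{weak} holds as soon as $\kappa_d^{-1}e^{-\beta/8}\le(\ep_0/2)^4$.

For large $\beta$, Proposition \ref{general} now gives
\[
\big\langle\cos2(\theta_x-\theta_y)\big\rangle_{\beta,L}=\E\big\langle\chi(U_x)\overline{\chi(U_y)}\big\rangle_{\mathbf b}\ge\tfrac12(2|x-y|)^{-C_1/J}\ge\tfrac14|x-y|^{-4dC_1/\beta},
\]
and the theorem is proved.\qed

\end{document}
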